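\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Tubular Neighborhoods of Nodal Sets]
{Tubular Neighborhoods of Nodal Sets on Smooth Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

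\begin{abstract}
We find the optimal bounds, in terms of $t=\mu\delta$, for the volume of the $\delta$-neighborhood of the nodal set of an eigenfunction with eigenvalue $\mu^2$ on a smooth closed manifold of dimension $n\geq3$. The lower bound is $t^2\log(1/t)$ if $n=3$ and $t^2$ if $n\geq4$, and the only upper bound is the trivial one. The linear lower bound known for analytic metrics survives up to a factor $(\log\mu)^{n-2}$, whose exponent is optimal in dimension three. Our examples also show that quasi-symmetry of the sign of eigenfunctions fails for smooth metrics.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq3$. Let $\phi_\mu\not\equiv0$ be a real solution of
$$\Delta\phi_\mu+\mu^2\phi_\mu=0,\qquad \mu>0,$$
with zero set $\cN_\mu$. We study the volume of
$$T_{\mu,\delta}=\{x\in M:\dist(x,\cN_\mu)<\delta\}.$$
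For $0<t\leq1/2$ put
$$\omega_3(t)=t^2\log(1/t),\qquad \omega_n(t)=t^2\quad(n\geq4).$$

\begin{theorem}\label{thm:lower}
There is $c=c(M,g)>0$ such that, for $\mu\delta\leq1/2$,
$$\Vol(T_{\mu,\delta})\geq c\,\max\left\{\omega_n(\mu\delta),\ \frac{\mu\delta}{\log^{n-2}(2+\mu)}\right\}.$$
\end{theorem}

\begin{theorem}\label{thm:sharp}
For each $n\geq3$, every $C^\infty$ neighborhood of the round metric on $S^n$ contains a smooth metric with the following properties.
\begin{itemize}
\item[(i)] For every $0<t\leq1/2$,
$$\liminf_{\mu\to\infty}\Vol(T_{\mu,t/\mu})\leq C_n\omega_n(t),\qquad
\limsup_{\mu\to\infty}\Vol(T_{\mu,t/\mu})=\Vol(S^n).$$
\item[(ii)] Along a sequence of eigenfunctions and radii with $\mu\to\infty$ and $\mu\delta\to0$,
$$\Vol(T_{\mu,\delta})\leq\mu\delta\,\frac{(\log\log\mu)^{3n}}{(\log\mu)^{(n-1)/2}}.$$
\item[(iii)] Along a sequence of eigenfunctions with $\mu\to\infty$, the volume of $\{\phi_\mu\leq0\}$ tends to zero faster than any power of $1/\log\mu$.
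\end{itemize}
\end{theorem}

Thus $\omega_n$ is, up to a constant, the best lower bound in terms of $\mu\delta$ that holds for all smooth metrics, and no nontrivial upper bound of this form holds. For $n=3$ the power of $\log\mu$ in Theorem~\ref{thm:lower} is also the best possible.

These statements should be compared with the analytic case.

\begin{theorem}[Jakobson and Mangoubi \cite{JM}]\label{thm:JM}
If $(M,g)$ is real analytic, then $C_1\mu\delta\leq\Vol(T_{\mu,\delta})\leq C_2\mu\delta$ for $\mu\delta\leq C_3$.
\end{theorem}

For smooth metrics, Georgiev and Mukherjee \cite{GM} obtained the lower bound $c_\eps\mu^{1-\eps}\delta$ and the upper bound $C\mu^{C}\delta$. Theorem~\ref{thm:lower} replaces the loss $\mu^\eps$ by a power of $\log\mu$. Logunov \cite{L2} proved $\Vol_{n-1}(\cN_\mu)\geq c\mu$, which is the limit $\delta\to0$ of the lower bound in Theorem~\ref{thm:JM}. One might therefore expect that bound to hold for all smooth metrics. By Theorem~\ref{thm:sharp} it does not.

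The failure of the linear upper bound, as $\delta\to0$, follows from the recent counterexamples to Yau's conjecture \cite{O2,O3}. Part (i) shows that a tube much thinner than the wavelength $1/\mu$ may even fill almost the whole manifold. Part (iii) shows that the quasi-symmetry theorem of Donnelly and Fefferman \cite{DF}, namely $\Vol\{\pm\phi_\mu>0\}\geq c$ for analytic metrics, does not extend to smooth metrics when $n\geq3$. For smooth surfaces such an extension has been announced by Logunov and Nazarov (see \cite{MW}).

The bound by $\omega_n$ is a short Rayleigh quotient argument, close in spirit to \cite{FS}; the difficulty lies in its optimality. The logarithmic bound uses an almost extremal ball, as in \cite{L2}, and propagation of smallness \cite{LM}. For Euclidean harmonic functions, Wang \cite{W} has also combined an extremal ball with estimates of $\nabla\log|u|$.

The proof of Theorem~\ref{thm:sharp} builds on the scheme of \cite{O2}. One constructs a weight $\Psi$ satisfying a Hessian inequality, realizes $e^\Psi$ as the size of a random sum of complex waves, corrects the metric, and makes the eigenvalue simple. The idea of increasing $|\nabla\Psi|$ by a preparatory oscillation followed by a transverse corrugation also appears there. We need two further ingredients. First, we make $|\nabla\Psi|$ much larger than $\mu$ on almost all of the sphere, at a quantitative rate and down to the wavelength scale. Second, we use this large gradient to cover almost all of the sphere by \emph{pits}, in which the waves are dominated by a positive solution. A pit wider than the wavelength must contain zeros, and we confine them to a tree of thin tubes. The tubes are modeled on functions of Mittag-Leffler type; compare \cite{NPS,Gl}.

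\subsection{A Reader's Guide}
Sections~\ref{sec:local} and~\ref{sec:lower} prove Theorem~\ref{thm:lower} and are independent of the rest. Section~\ref{sec:weights} turns weights into eigenfunctions. Section~\ref{sec:sockets} describes a local operation on weights, which is iterated in Section~\ref{sec:sphere}. In Section~\ref{sec:fixed} we pass to a single metric. Section~\ref{sec:discussion} says what remains open.

\section{Nodal Tubes in Small Balls}\label{sec:local}

Write $\phi=\phi_\mu$, $\cN=\cN_\mu$ and $T_\delta=T_{\mu,\delta}$. Let $r_0=c/\mu$ with $c$ small. On a ball of radius $10r_0$ the eigenequation has a solution with values in $[1,2]$, and the quotient of $\phi$ by it obeys the maximum principle. Hence $\sup_\Omega|\phi|\leq2\sup_{\partial\Omega}|\phi|$ for subdomains $\Omega$ of such a ball. Also, $\phi$ takes both signs on each sphere of radius at most $r_0$ about a zero. Consequently
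\begin{equation}\label{eq:thread}
\Vol(T_\delta\cap B(x,r))\geq cr\delta^{n-1}\qquad(x\in\cN,\ \delta\leq r\leq r_0).
\end{equation}

For a ball $B$ of radius $r\leq r_0$ define
$$N(B)=3+\sup_{2B'\subseteq B}\log\frac{\sup_{2B'}|\phi|}{\sup_{B'}|\phi|},$$
where $B'$ runs over balls. This quantity increases with $B$. We use the following known facts. Results on harmonic functions are applied to $\phi(x)e^{\mu x_{n+1}}$ on $M\times\RR$.

\begin{itemize}
\item[(K1)] $\cN$ is $C/\mu$-dense \cite{Bru}. By the Harnack and gradient estimates, it follows that $|\nabla\log|\phi||\leq C/\dist(\cdot,\cN)$.
\item[(K2)] $N(B)\leq C(1+\mu)$ by \cite{DF}. Almost monotonicity of the doubling index (see \cite{L1}) gives $N(B)\leq C+C\log(\sup_{4B}|\phi|/\sup_B|\phi|)$.
\item[(K3)] There is $\nu\in(0,1)$ such that, if $|\phi|\leq e^m$ on half the volume of a coordinate cube $q$ of side at most $r_0$, then \cite{LM}
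$$\log\sup_q|\phi|-m\leq C+\nu\Bigl(\log\sup_{2q}|\phi|-m\Bigr)^+.$$
\item[(K4)] There is $N_0$ such that a disjoint family of balls $B'$ of radius $\eta\leq r/10$, centered in $\frac34B$ and with $N(B')>N_0$, has at most $CN(B)^C(r/\eta)^{n-1-c}$ members.
\end{itemize}

Fact (K4) is an iteration of \cite[Theorem 5.1]{L1}. That theorem provides constants $A$, $c$ and $N_0'$ with the following property. If a small cube in $M\times\RR$ with maximal doubling index $N$ is cut into $A^{n+1}$ equal cubes, at most $A^n/2$ of them have index above $\max(N/(1+c),N_0')$. After $k$ subdivisions, the number of cubes with index above $N_0'$ is therefore at most
$$\sum_{j\leq C\log N}\binom kj A^{(n+1)j}(A^n/2)^{k-j}\leq N^C(3/4)^kA^{nk}.$$
The index is invariant under translation in $x_{n+1}$, so division by $A^k$ gives (K4).

\begin{lemma}\label{lem:bounded}
Let $B=B(x,r)$ with $x\in\cN$ and $\delta\leq r\leq r_0$. If $N(B)\leq N_1$, then $\Vol(T_\delta\cap B)\geq c(N_1)\delta r^{n-1}$.
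\end{lemma}
\begin{proof}
Since $\phi(x)=0$, Harnack's inequality gives
$$\sup_{B/2}(\pm\phi)\geq c\sup_{B/4}|\phi|\geq c(N_1)\sup_B|\phi|.$$
By the gradient estimate, $\frac34B$ contains two balls of radius $c(N_1)r$ on which $\phi$ has opposite signs. Each of the parallel segments joining them meets $\cN$. Now apply Fubini's theorem.
\end{proof}

\begin{proposition}\label{prop:local}
Let $B=B(x,r)$ with $x\in\cN$ and $\delta\leq r\leq r_0$. Then
$$\Vol(T_\delta\cap B)\geq c\,\delta r^{n-1}(\log N(B))^{2-n}.$$
\end{proposition}
\begin{proof}
Fix $\phi$ and $\delta$. Let $\alpha>0$ be the infimum of
$$\frac{\Vol(T_\delta\cap B)(\log N(B))^{n-2}}{\delta r^{n-1}}$$
over all such balls. Choose $B$ for which this ratio is at most $2\alpha$, and put $N=N(B)$. By Lemma~\ref{lem:bounded} it suffices to rule out that both $\alpha\leq\alpha_0$ and $N\geq N_1$, where $\alpha_0$ is small and $N_1=N_1(\alpha_0)$ is large. Assume both. Use normal coordinates, rescaled so that $B$ is the unit ball.

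\emph{Step 1: larger tubes.} For $\delta\leq s\leq1/10$ take a maximal disjoint family of balls of radius $s$ centered on $\cN\cap\frac34B$. Their triples cover $T_s\cap\frac12B$. Each contains a part of $T_\delta$ of volume at least $\alpha\delta s^{n-1}(\log N)^{2-n}$, so there are at most $2s^{1-n}$ of them. Thus $\Vol(T_s\cap\frac12B)\leq Cs$.

Put $\eta=\max(\delta,N^{-C_1})$ with $C_1$ large. By \eqref{eq:thread}, $\eta\leq C\alpha_0^{1/(n-2)}/\log N$. Summing over dyadic $s$ and using (K1), we get
\begin{equation}\label{eq:loggrad}
\int_{\frac12B\setminus T_{\eta/2}}|\nabla\log|\phi||\leq C\log N.
\end{equation}
Moreover,
\begin{equation}\label{eq:thin}
\Vol(T_\eta\cap\tfrac12B)\leq C\alpha_0\,\eta(\log N)^{2-n}.
\end{equation}
This is clear if $\eta=\delta$. Otherwise take $s=\eta$ above. By Lemma~\ref{lem:bounded}, at most $C\alpha(\log N)^{2-n}\eta^{1-n}$ of the balls have index at most $N_0$. By (K4) there are at most $N^{-1}\eta^{1-n}$ others.

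\emph{Step 2: light cubes.} Let $a=1/(10n)$, and let $J\asymp\log N$ be the least even integer with $\nu^{J/3}\leq1/N$. Put $\rho=a/J$ and $Q_j=[-j\rho,j\rho]^n$. Tile $Q_J$ by cubes $q$ of side $\rho$. Call $q$ \emph{light} if $\Vol(T_\eta\cap3q)\leq c_0\eta\rho^{n-1}$, where $c_0=c_0(n)$ is small. If $\alpha_0$ is small enough, then $\eta\leq c_0\rho$, and by \eqref{eq:thin} all but $J/10$ of the cubes are light.

Let $q$ be light, and let $y,z$ be independent uniform points of $3q$. For $f\geq0$ we have the elementary segment inequality
$$\mathbb E\int_{[y,z]}f\leq C\rho^{1-n}\int_{3q}f.$$
A segment of length at least $\eta$ which meets $T_{\eta/2}$ has length at least $\eta/4$ inside $T_\eta$. So $[y,z]$ meets $T_{\eta/2}$ with probability at most $Cc_0$. By \eqref{eq:loggrad} and Markov's inequality, with probability at least $1-3^{-n}/4$ we have
$$\bigl|\log|\phi(y)|-\log|\phi(z)|\bigr|\leq H:=C(\log N)^n.$$
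Fixing a suitable $z$, we find $m_q$ such that $|\log|\phi|-m_q|\leq H$ on $3q$ outside a set of measure $|q|/4$. In particular $|m_q-m_{q'}|\leq2H$ for adjacent light cubes.

\emph{Step 3: the index drops.} At least $J/3$ of the layers $Q_j\setminus Q_{j-1}$ with $J/2\leq j<J$ consist of light cubes. Call them clean. At least $cJ^{n-1}>J$ columns of cubes in the $x_1$ direction meet $B(0,a/20)$, so one of these columns consists of light cubes. It connects all the clean layers. Hence there is a number $m$ such that
$$\bigl|\log|\phi|-m\bigr|\leq H':=CHJ^n$$
on three quarters of each cube of this column and of the clean layers.

Put $M_j=(\log\sup_{Q_j}|\phi|-m-H')^+$. This sequence is nondecreasing. For a clean layer, (K3) and the maximum principle give $M_j\leq C+\nu M_{j+1}$. Since $M_J\leq M_{J/2}+CN$, we obtain
$$M_{J/2}\leq C+N^{-1}(M_{J/2}+CN),$$
so $M_{J/2}\leq C$.

Let $B'=B(0,a/10)$. Then $4B'\subset Q_{J/2}$ and $\log\sup_{B'}|\phi|\geq m-H'$. By (K2), $N(B')\leq C(\log N)^{2n}$. The definition of $\alpha$, applied to $B'$, now gives
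$$\alpha\leq C\alpha\,(\log\log N/\log N)^{n-2}.$$
This is false for large $N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

By monotonicity in $\delta$ we may assume that $t=\mu\delta$ is small. By (K1) there are $c\mu^n$ disjoint balls of radius $r_0$ centered on $\cN$. Summing Proposition~\ref{prop:local} over them and using (K2), we get the second bound.

For the first bound, write $d=\dist(\cdot,\cN)$ and $V(s)=\Vol(T_s)$. Every nodal domain has first Dirichlet eigenvalue $\mu^2$. Hence
$$\mu^2\int f^2\leq\int|\nabla f|^2$$
for Lipschitz functions $f$ vanishing on $\cN$. The choice $f=\min(1,d/\delta)$ gives $t^2(\Vol(M)-V(\delta))\leq V(\delta)$, so $V(\delta)\geq ct^2$.

Now let $n=3$. Applying \eqref{eq:thread} to a maximal disjoint family of balls of radius $s$ centered on $\cN$, we find $V(s)\leq C(s/\delta)^2V(\delta)$ for $\delta\leq s\leq r_0$. Put $s_0=\delta t^{-1/2}$. If $V(s_0)\geq\Vol(M)/2$, then $V(\delta)\geq ct$ and we are done. Otherwise take $f=\min\{1,\log^+(d/\delta)/\log(s_0/\delta)\}$. Summation over dyadic values of $d$ gives
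$$\frac{\mu^2\Vol(M)}2\leq\int|\nabla f|^2\leq\frac{CV(\delta)}{\delta^2\log(1/t)},$$
which is the required bound. \qed

\section{From Weights to Eigenfunctions}\label{sec:weights}

From now on $g$ is fixed, $\mu\to\infty$, and $L=\Delta_g+\mu^2$. Functions depend on $\mu$, while constants do not. We write $X\lessapprox Y$ for $X\leq(\log\mu)^CY$.

A function $f$ is \emph{moderate} relative to a positive function $E$ if $|\nabla^jf|\leq\mu^{C_j}E$ for each $j$ and large $\mu$. It is \emph{negligible} relative to $E$ if $|\nabla^jf|\leq\mu^{-A}E$ for each $j,A$ and large $\mu$. When $E$ is not mentioned, $E=1$.

At points where $dP\neq0$ put
$$S(P)=\max_{|\xi|=1,\ dP(\xi)=0}\nabla^2P(\xi,\xi)+\frac{\nabla^2P(\nabla P,\nabla P)}{|\nabla P|^2+\mu^2}.$$
The inequality $S(P)>0$ is the strictness condition of \cite{O2}, a form of H\"ormander's bracket condition (see \cite{DSZ}). We need a quantitative version which is preserved under taking maxima.

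\begin{definition}\label{def:adm}
A function $\Psi$ is \emph{admissible} at $x$ if, on some ball $B(x,s)$ with $s\leq1$, there is a smooth $P\leq\Psi$ with $P(x)=\Psi(x)$ such that, with $\Lambda=|\nabla P(x)|$,
$$\mu\lessapprox\Lambda\leq\mu^2,\qquad \Lambda s\geq e^{\sqrt{\log\mu}},\qquad S(P)(x)\gtrapprox\Lambda/s,$$
and $|\nabla^2P|+s|\nabla^3P|\lessapprox\Lambda/s$ on the ball. On a set of points $x$, the implied constants must be uniform.
\end{definition}

\begin{lemma}\label{lem:waves}
Let $\Psi$ be admissible at $x$. There are real functions $w_0,\dots,w_n$, supported in $B(x,\mu^{-1/3})$, such that $w_i$ is moderate and $Lw_i$ is negligible relative to $e^\Psi$. The matrix with rows $e^{-\Psi(x)}(w_i(x),\nabla w_i(x))$ has an inverse of norm at most $\mu^C$.
\end{lemma}
\begin{proof}
Use normal coordinates $y$ at $x$. Let $p$ and $H$ be the gradient and Hessian of $P$ at $x$. Take $\xi\perp p$ in the direction which realizes $S(P)$, with $|\xi|^2=\Lambda^2+\mu^2$. Then $\zeta=p+i\xi$ satisfies $\zeta\cdot\zeta=-\mu^2$. Put
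$$\kappa=\frac{H(p,p)+H(\xi,\xi)}{|p|^2+|\xi|^2}\gtrapprox\frac\Lambda s,\qquad R=H-\kappa I.$$
Since $R(p,p)=-R(\xi,\xi)$, there is a real symmetric $R'$ with $R'\xi=Rp$, $R'p=-R\xi$ and $|R'|\lessapprox\Lambda/s$. Then $B=R+iR'$ satisfies $B\zeta=0$. Set
$$\Theta=P(x)+\zeta\cdot y+\tfrac12By\cdot y,\qquad N=\Lambda s,\qquad\rho=sN^{-2/5}.$$
We have $\mu^{-2}\leq\rho\leq\mu^{-1/3}$ and $\kappa\rho^2\gtrapprox N^{1/5}$. By Taylor's formula,
\begin{equation}\label{eq:decay}
\re\Theta\leq\Psi-\kappa|y|^2/4\qquad(|y|\leq\rho).
\end{equation}

Replace the coefficients of $\Delta_g$ by their Taylor polynomials of a fixed degree $l$, and call the resulting version of $L$ by the name $L_l$. Introduce complex coordinates by $y=\rho(z_1\zeta/|\xi|+z')$, where $z'=(z_2,\dots,z_n)$ are orthonormal coordinates on $\xi^\perp$. Because $\zeta\cdot\zeta=-\mu^2$ and $B\zeta=0$,
$$\frac{\rho}{2|\xi|}\,e^{-\Theta}L_l\,e^\Theta=\partial_{z_1}+\cE,$$
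where $\cE$ is a second order operator with small polynomial coefficients. Indeed, on the polydisk $|z_j|<10$ they are
$$\lessapprox\frac1{\Lambda\rho}+\frac\rho s+\frac{\Lambda\rho^3}{s^2}\leq3N^{-1/5}.$$

Let $\cI$ denote integration in $z_1$ from $0$, and let $J=\lfloor N^{1/20}\rfloor$. For $a^0\in\{1,z_2,\dots,z_n\}$ put $a=\sum_{j<J}(-\cI\cE)^ja^0$. Apply Cauchy's estimates on $J$ nested polydisks. Each application of $\cE$ or $\cI\cE$ multiplies the supremum by at most $CJ^2N^{-1/6}\leq1/2$. So $a=O(1)$ and $(\partial_{z_1}+\cE)a=O(2^{-J})$ on $|z_j|<5$.

Let $W=\chi(y/\rho)e^\Theta a$, where $\chi$ is a cutoff in the unit ball equal to $1$ near $0$. By \eqref{eq:decay}, $W$ is moderate relative to $e^\Psi$, with exponents independent of $l$. The errors from $\chi$ and from $2^{-J}$ are negligible, since $N\geq e^{\sqrt{\log\mu}}$. The $j$-th derivatives of $(L-L_l)W$ are $O(\mu^{C_j}\rho^le^\Psi)$. Letting $l$ tend to infinity slowly enough with $\mu$, we make $LW$ negligible.

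Finally, $a=a^0$ on $\xi^\perp$. Take, in this order, $\re W$ for $a^0=1,z_2,\dots,z_n$ and $\im W$ for $a^0=1$. List their values, their derivatives along $\xi^\perp$, and their derivatives along $\xi$. After division by $e^{\Psi(x)}$ the matrix is triangular. Its entries are at most $\mu^C$, and its diagonal is $1,\rho^{-1},\dots,\rho^{-1},|\xi|+O(\rho^{-1})$.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $\Psi\leq\Phi$ be $\mu^C$-Lipschitz functions, with $\Psi$ admissible on $\cW=\{\Phi-\Psi<\log^2\mu\}$. Let $u_0$ be real and moderate, and $Lu_0$ negligible, relative to $e^\Phi$. Assume that $|u_0|+|\nabla u_0|\geq e^\Phi$ wherever $\Phi>\Psi$.

Then there are a function $w$, moderate relative to $e^\Psi$ and supported within $\mu^{-1/3}$ of $\cW$, a negligible function $f$, and a metric $\tilde g$ with $\tilde g-g$ negligible, such that $u=u_0+w$ and $\phi=(1+f)u$ satisfy
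\begin{equation}\label{eq:size}
\Delta_{\tilde g}\phi+\mu^2\phi=0,\qquad \mu^{-C}e^\Phi\leq|\phi|+|\nabla\phi|\leq\mu^Ce^\Phi.
\end{equation}
The function $f$ is supported in those components of $\{|\nabla u|<2|u|\}$ on which $Lu\not\equiv0$, and $\tilde g=g$ outside the support of $L\phi$.
\end{proposition}
\begin{proof}
\emph{Step 1: superposition.} Choose a $\mu^{-C}$-net in $\cW$. Take it so fine that the matrix bound of Lemma~\ref{lem:waves} holds at each point of $\cW$ for the functions attached to the nearest net point. Let $w$ be the sum of all these functions, with independent coefficients uniform in $[-1,1]$. For every choice of coefficients, $w$ is moderate and $Lw$ is negligible relative to $e^\Psi$.

Put $Z=e^{-\Phi}(u,\nabla u)$. For large $C_1$ we have $|Z|\geq1/4$ outside the set $X=\{\Phi-\Psi\leq C_1\log\mu\}\subset\cW$. For some $C_2$, the function $|Z|$ is $\mu^{C_2}$-Lipschitz, and for $x\in X$ the random vector $Z(x)\in\RR^{n+1}$ has density at most $\mu^{C_2}$. Take a $\tau$-net of $X$ with $O(\tau^{-n})$ points. The probability that $|Z|\leq2\mu^{C_2}\tau$ at one of them is $O(\mu^{(n+2)C_2}\tau)$. This is less than $1$ if $\tau$ is a suitable negative power of $\mu$. So we can fix coefficients for which $|Z|\geq\mu^{-C}$ everywhere.

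\emph{Step 2: correction near critical points.} On $\{|\nabla u|<2|u|\}$ put
$$v=\log|u|,\qquad q=Lu/u,\qquad \cD=\Delta+2\nabla v\cdot\nabla.$$
Here $q$ is negligible, $\nabla v$ is moderate, and $\Delta v=q-\mu^2-|\nabla v|^2$. Bochner's formula gives
$$\tfrac12\cD|\nabla v|^2=|\nabla^2v|^2+\nabla v\cdot\nabla q+\operatorname{Ric}(\nabla v,\nabla v)\geq\mu^4/(2n).$$
Thus $b=5-|\nabla v|^2\in[1,5]$ satisfies $(\cD+q)b\leq-1$.

Choose a regular value $\lambda\in(3,4)$ of $|\nabla v|^2$. Because of the barrier $b$, the equation $(\cD+q)f_0=-q$ has a unique solution in $\{|\nabla v|^2<\lambda\}$ with zero boundary values, and $|f_0|\leq5\sup|q|$ on each component. The set $\{|\nabla v|^2\leq2\}$ is at distance at least $\mu^{-C}$ from the boundary. By interior estimates, $f_0$ is negligible there.

Put $f=\chi(|\nabla v|^2)f_0$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Note that $L((1+f_0)u)=u(q+(\cD+q)f_0)=0$. Hence $L\phi$ is supported in $\{|\nabla u|\geq|u|\}$, where $|\nabla\phi|\geq\mu^{-C}e^\Phi$. It is negligible relative to $e^\Phi$.

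\emph{Step 3: the metric.} Put
$$F=-L\phi/|\nabla\phi|^2,\qquad\alpha=\phi F,\qquad\beta=-\mu^{-2}\dv(F\nabla\phi).$$
The functions $\alpha$ and $\beta$ are negligible and vanish outside the support of $L\phi$. By the product rule,
$$\dv((1+\alpha)\nabla\phi)+\mu^2(1+\beta)\phi=0.$$
Define $\tilde g$ by multiplying lengths by $A=((1+\beta)/(1+\alpha))^{1/2}$ in the direction of $\nabla\phi$, and by $((1+\beta)/A)^{1/(n-1)}$ in the orthogonal directions. The volume form is multiplied by $1+\beta$ and the gradient of $\phi$ by $A^{-2}$. The last identity therefore says that $\Delta_{\tilde g}\phi+\mu^2\phi=0$.
\end{proof}

\section{Sockets and Plugs}\label{sec:sockets}

Fix $m\geq n+1$ and put $\sigma=(\log\mu)^{-m}$. We work in a chart in which $g$ is comparable to the Euclidean metric. Cubes, ellipsoids, affine functions and the measure $|\cdot|$ refer to this chart. The operation described here will be repeated many times, and none of the constants depends on the number of repetitions.

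\begin{definition}
A \emph{socket} of a function $\Psi$ consists of an ellipsoid $Q$ of diameter $r$, an affine function $\ell$, and a number $s$, called the \emph{mesh}, such that
$$\sigma^{-3}r^2\leq s\leq\sigma\operatorname{inradius}(Q),\qquad r\lessapprox s,$$
$$\Psi\geq\ell+\Lambda s/\sigma\ \text{ on }Q\setminus(1-\sigma)Q,\qquad
\Psi\leq\ell-\Lambda s/\sigma\ \text{ on }(1-2\sigma)Q.$$
Here $\Lambda$, the \emph{slope}, is the value of $|d\ell|_g$ at the center of $Q$.
\end{definition}

If $P=\ell+O(\Lambda s)$ on $Q$, then $\max(\Psi,P)$ equals $P$ on $(1-2\sigma)Q$ and $\Psi$ outside $(1-\sigma)Q$. So $P$ can be glued in without a cutoff. We first show that a small perturbation creates sockets almost everywhere. We call this \emph{carving}.

\begin{lemma}\label{lem:carve}
Let $s\leq1$. Suppose that on a cube $R$ of side $\sigma s$ a smooth function $P$ satisfies
$$|\nabla P|\geq c\sigma\Lambda,\qquad|\partial^jP|\leq C\Lambda s^{1-j}\ \ (1\leq j\leq3),\qquad S(P)\geq c\sigma^4\Lambda/s.$$
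Then there is $\tilde P$ with $\tilde P-P\in C_c^\infty(R)$ such that
\begin{itemize}
\item[(a)] $|\tilde P-P|+s|\nabla(\tilde P-P)|\leq\sigma^3\Lambda s$;
\item[(b)] $|\partial^j\tilde P|\lessapprox\Lambda s^{1-j}$ for $1\leq j\leq3$, and $S(\tilde P)\gtrapprox\Lambda/s$;
\item[(c)] $\tilde P$ has disjoint sockets which fill all but a fraction $C\sigma$ of $R$. Their slopes are the values of $|\nabla\tilde P|$ at their centers. Their meshes lie in $[\sigma^as,\sigma s]$, where $a=a(n)\geq2$.
\end{itemize}
\end{lemma}
\begin{proof}
Rescale so that $s=\Lambda=1$. This replaces $\mu$ by $\mu/\Lambda$ in the definition of $S$. Uniformly in that parameter, $S$ is a locally Lipschitz function of the point and of the $2$-jet. Its Lipschitz constant is polynomial in the size of the jet and in $1/|dP|$. Choose numbers
$$\sigma^{-1}\ll K\ll K'\ll\eps^{-1}\ll\tau^{-1}\ll\theta^{-1},$$
each a sufficiently large fixed power of the preceding one. For a cube $q$, let $\chi_q$ be a standard cutoff supported in $(1-\sigma)q$ and equal to $1$ on $(1-2\sigma)q$.

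\emph{Step 1: making $S$ large.} Let $\beta$ be $1$-periodic, with $\|\beta\|_{C^3}\leq C\sigma^{-2}$ and $\beta''=1$ outside an interval of length $\sigma$ in each period. Consider a grid cube $q\subset R$ of side $\eps$ and center $x_0$. Let $\xi$ realize $S(P)(x_0)$. Since $n\geq3$, there is a linear function $e$ whose gradient at $x_0$ is a unit vector orthogonal to $\xi$ and to $\nabla P(x_0)$. On $q$ put
$$P_1=P+K'\tau^2\chi_q\,\beta(e/\tau).$$
Up to errors smaller than any prescribed power of $1/K'$, at each point of $q$ we have
$$dP_1=dP(x_0),\qquad\partial^2P_1=\partial^2P(x_0)+b\,de\otimes de,\qquad b=K'\chi_q\beta''(e/\tau).$$
The term containing $b$ vanishes on $\xi$ and on $\nabla P(x_0)$. So $S(P_1)\geq c\sigma^4/2$ on $q$. Testing with $\nabla e$ in place of $\xi$, we get $S(P_1)\geq K'/2$ where $b=K'$.

\emph{Step 2: making the function convex.} The grid cubes $q'$ of side $\theta$ on which $\chi_q=\beta''(e/\tau)=1$ fill all but a fraction $C\sigma$ of $R$. On such a cube, with center $x'$, put
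$$\tilde P=P_1+\tfrac12K\chi_{q'}|x-x'|^2.$$
Elsewhere put $\tilde P=P_1$. The gradient changes by $O(K\theta/\sigma)$ and the Hessian by $O(K/\sigma^2)$. Hence $S(\tilde P)\geq K'/4$ on $q'$, and (a) and (b) follow. On $(1-2\sigma)q'$ we have
$$\partial^2\tilde P=H_0+O(1),\qquad H_0=KI+K'de\otimes de.$$

\emph{Step 3: packing.} A unit cube can be filled, up to volume $C\sigma$, by disjoint balls of radii at least $\sigma^C$. To see this, remove the inscribed ball and cut the rest into Whitney cubes of sides $l_i$. Since $\sum l_i^n<1$ and $\sum l_i^{n-1/2}<\infty$, we have $\sum l_i^{n-c}<1$ for some $c>0$. Repeat in each of these cubes, and so on. The resulting balls fill the unit cube up to a null set, and the $(n-c)$-th powers of their radii have a finite sum. So the balls of radius less than $\sigma^{1/c}$ have total volume at most $C\sigma$.

Apply this in coordinates orthonormal for $H_0$. We fill all but a fraction $C\sigma$ of $(1-2\sigma)q'$ by ellipsoids $Q=\{|x-z|_{H_0}\leq\rho\}$ with $\sigma^C\theta\leq\rho\leq\theta$. If $\ell_z$ is the tangent affine function of $\tilde P$ at $z$, then
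$$\tilde P-\ell_z=\tfrac12|x-z|_{H_0}^2(1+O(1/K))\quad\text{on }Q.$$
Put $\ell=\ell_z+\frac12\rho^2(1-\frac32\sigma)^2$. Then $\tilde P-\ell\geq c\sigma\rho^2$ on $Q\setminus(1-\sigma)Q$, and $\tilde P-\ell\leq-c\sigma\rho^2$ on $(1-2\sigma)Q$. The diameter of $Q$ is $r=2\rho/\sqrt K$, and its inradius is at least $cr\sqrt{K/K'}$. Hence $Q$ is a socket with mesh $\sigma^{-3}r^2$. As the original $s$ is at most $1$, it remains a socket when the scaling is undone.
\end{proof}

We next define the functions to be glued in. Fix small constants $\eps_2\ll\eps_1$ depending only on $n$, and let $\tau=e^{-2/\eps_2}$. On $\RR^n$ put
$$h(x)=-\eps_1\cos^2x_2\cos^2x_3.$$
Let $V$ be the $\pi\ZZ^n$-periodic extension of
$$\eps_2\chi(x)\bigl(|x|^2+\log(|x|^2+\tau|x_2|+\tau^2)\bigr),$$
where $\chi\geq0$ equals $1$ for $|x|\leq1/10$ and $0$ for $|x|\geq1/5$. The function $V$ is the maximum of two smooth \emph{branches}, obtained by replacing $|x_2|$ by $\pm x_2$.

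Given a socket, choose affine coordinates $y$, orthonormal for $g$ at its center $y=0$, in which $\ell=\ell(0)+\Lambda y_1$. Put $x=y/s$ and $\eta=s^2/r^2\gtrapprox1$. The \emph{plugs} of types I and II are
$$P_{\rm I}=\ell+\Lambda s\,(h(x)+\eta x_1^2),\qquad P_{\rm II}=P_{\rm I}+\Lambda s\,V(x).$$

\begin{lemma}\label{lem:plug}
If $\Lambda\geq c\sigma\mu$, then on $Q$ both plugs satisfy
$$|P-\ell|\leq C\Lambda s,\qquad|\partial^jP|\leq C\Lambda s^{1-j}\ \ (1\leq j\leq3),$$
$$|\nabla P|\geq c\Lambda,\qquad S(P)\geq c(|h|+\sigma^2\eta)\Lambda/s.$$
For $P_{\rm II}$, the upper bounds hold for each branch, and the lower bounds hold for a branch wherever it equals $P_{\rm II}$.
\end{lemma}
\begin{proof}
Work in the coordinates $x$, and divide $P$ by $\Lambda s$. The metric $s^{-2}g$ is $\delta_{ij}+O(r)$, with Christoffel symbols $O(s)$. Also $\eta x_1^2=O(1)$ and $\eta x_1=O(\sigma)$. The upper bounds follow.

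Consider $P_{\rm I}$. Its $x_1$-derivative is $1+O(\sigma)$. Choose a Euclidean unit vector $\xi$ in the $(x_2,x_3)$-plane with $dh(\xi)=0$. Where $h=0$, take it along a zero line of $h$, so that $\partial^2h(\xi,\xi)=0$. Where $h\neq0$,
$$\partial^2h(\xi,\xi)=h\,\partial^2\log|h|(\xi,\xi)\geq2|h|.$$
In both cases $dP_{\rm I}(\xi)=0$. Since $|dh|^2\leq C\eps_1|h|$, the contribution of $\partial^2h$ to the second term of $S$ is $O(\eps_1^2|h|+r^2)$. The contribution of $\eta x_1^2$ is at least $c\sigma^2\eta$, because $\Lambda\geq c\sigma\mu$. Thus the normalized value of $S$ is at least $|h|+c\sigma^2\eta-C(s+r^2)$. The last term is absorbed, since $r^2\leq s\leq\sigma^3\eta$.

For $P_{\rm II}$ it remains to treat $|x|\leq1/5$. It suffices to bound $|\nabla W|$ and $S(W)$ below by positive constants for $W=x_1+h+V$ in the Euclidean metric, since the remaining errors are $O(\sigma)$. For $1/10\leq|x|\leq1/5$ we have $|h|\geq\eps_1/2$, and the branches of $V$ are $O(\eps_2)$ in $C^2$. So the preceding computation applies.

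For $|x|\leq1/10$, the larger branch of $W$ increases in $|x_2|$ with derivative at least $c$. The Hessian of $h+\eps_2|x|^2$ is at least $2\eps_2I$. The logarithmic term is $\eps_2\log w$, where $w=|x-x_*|^2+3\tau^2/4$ and $x_*=\mp\tau e_2/2$. The Hessian of $\log w$ is at least $-2/w$ in all directions, and equals $2/w$ in directions orthogonal to $x-x_*$. Choosing $\xi$ orthogonal to $x-x_*$ and to $\nabla W$, we get $S(W)\geq2\eps_2$.
\end{proof}

Consider a plug $P$ of type II. Let $z\in\pi\ZZ^n$ be such that the ball $B_z=\{|x-z|<1/10\}$ lies in $(1-3\sigma)Q$. By the choice of $\tau$, we have $P\geq P(z)+2\Lambda s$ on $\partial B_z$. Put $b=P(z)+\Lambda s$. We call
$$\Omega=B_z\cap\{P<b+\sigma\Lambda s\}$$
a \emph{pit} of \emph{level} $b$, and $B_z\cap\{P\leq b-\sigma\Lambda s\}$ its \emph{floor}. In the metric $g$, the floor contains a ball of radius $c_ns$. By monotonicity in $|x_2|$, the set $B_z\cap\{|P-b|\leq C\sigma\Lambda s\}$ has volume $O(\sigma s^n)$.

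To \emph{fill} a socket of $\Psi$ means the following. Take a plug and a grid of cubes of side $\sigma s$. Carve the plug on each cube which lies in $(1-3\sigma)Q$, misses the pits, and is at distance at least $\sigma s$ from the hyperplanes $x_2\in\frac\pi2\ZZ$ and $x_3\in\frac\pi2\ZZ$. On these cubes $|h|\geq c\sigma^4$, so Lemma~\ref{lem:carve} applies. Then replace $\Psi$ on $Q$ by its maximum with the carved plug. The result has new sockets $Q'\subset Q$, with slopes $\Lambda'$ and with meshes in $[\sigma^as,\sigma s]$.

\begin{lemma}\label{lem:fill}
Suppose that $c\sigma\mu\leq\Lambda\leq\mu^{3/2}$ and $\Lambda s\geq e^{2\sqrt{\log\mu}}$. Then filling preserves admissibility. Moreover:
\begin{itemize}
\item[(I)] For type I, the new sockets fill all but a fraction $C\sigma$ of $Q$. We have $(1-C\sigma)\Lambda\leq\Lambda'\leq C\Lambda$ and
$$\sum|Q'|/\Lambda'\leq(1-c)|Q|/\Lambda.$$
\item[(II)] For type II, the new sockets and the floors together fill all but a fraction $C\sigma$ of $Q$. The floors fill at least a fraction $c$, and $c\Lambda\leq\Lambda'\leq C\Lambda$.
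\end{itemize}
\end{lemma}
\begin{proof}
Filling only raises $\Psi$. Where $\Psi$ is unchanged, the old function in Definition~\ref{def:adm} still serves. At other points use the larger branch of the carved plug, on a ball of radius $c\sigma s$.

The inradius of $Q$ is at least $s/\sigma$, so complete period cells fill all but a fraction $C\sigma$ of $Q$. This gives the volume statements. For type I the slope at a point $x$ is $\Lambda\bigl((1+|dh(x)|^2)^{1/2}+O(\sigma)\bigr)$, and the mean of $(1+|dh|^2)^{-1/2}$ is less than $1$. For type II use Lemma~\ref{lem:plug}.
\end{proof}

\section{The Construction on the Sphere}\label{sec:sphere}

Let $g_0$ be the round metric on $S^n\subset\RR^{n+1}$. Let $\gamma$ be the great circle $X_1^2+X_2^2=1$, and let $\vartheta$ be the round distance to $\gamma$. For $\mu^2=k(k+n-1)$, the function $Y=\re(X_1+iX_2)^k$ is an eigenfunction of $g_0$. It satisfies
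\begin{equation}\label{eq:Y}
|Y|\leq\cos^k\vartheta\leq|Y|+|\nabla Y|,\qquad|\nabla Y|^2=k^2(\cos^{2k-2}\vartheta-Y^2).
\end{equation}
Let $\cG$ be the set of smooth metrics which equal $g_0$ near $\gamma$ and satisfy $\|g-g_0\|_{C^2}<\eps_0$. Here $\eps_0$, and $t_0$ below, are small constants depending only on $n$. Put
$$t_\mu=\bigl((\log\log\mu)^6/\log\mu\bigr)^{(n-1)/2}.$$

\begin{proposition}\label{prop:main}
Let $g\in\cG$ and $m\geq n+1$, and choose one of the following properties:
\begin{itemize}
\item[(a)] $\Vol(S^n\setminus T_{\mu,\delta})\leq(\log\mu)^{1-m}$ for $\delta=1/(\mu\log\mu)$;
\item[(b)] $\Vol\{\phi\leq0\}\leq(\log\mu)^{1-m}$;
\item[(c)] $\Vol(T_{\mu,t/\mu})\leq C_n\omega_n(t)$ for a prescribed $t=t(k)\in[t_\mu,t_0]$.
\end{itemize}
For all large $k$ there are $\tilde g\in\cG$ and an eigenfunction $\phi$ of $\tilde g$, with eigenvalue $\mu^2$ and equal to $Y$ near $\gamma$, which have this property. As $k\to\infty$, $\tilde g\to g$ in $C^\infty$.
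\end{proposition}

The proof occupies the rest of this section. We may assume that $g=g_0$ on $\{\vartheta\leq3\sigma\}$.

\subsection{The initial weight}\label{sub:initial}
Start with $\Psi=\max(P_0,P_+,P_-)$, where
$$P_0=\tfrac k2\log(\cos\vartheta\cos\sigma),\qquad P_\pm=k(e^{\pm X_1}-C_0)$$
and $C_0$ is a large constant. The maximum equals $P_0$ only where $\cos\vartheta\geq c$. It equals $P_\pm$ only where $\cos\vartheta$, and hence $X_1$, is small. In the latter region the round Hessian of $P_\pm$ is close to $k\,dX_1^2$, so $S(P_\pm)\geq c\mu$.

For $P_0$, take $\xi$ in the direction of rotation of the $(X_1,X_2)$-plane. In the round metric this gives
$$S(P_0)\geq\frac k2\tan^2\vartheta\;\frac{\mu^2-k^2/4}{\mu^2+(k^2/4)\tan^2\vartheta}\geq c\mu\vartheta^2.$$
Now $|\nabla P_0|\asymp\mu\vartheta$, while $g-g_0$ and its first derivatives are $O(\eps_0\vartheta)$. So passing to $g$ changes the tested expression by $O(\eps_0\mu\vartheta^2)$, and both lower bounds persist. Thus $\Psi$ is admissible on $\{\vartheta\geq\sigma/2\}$.

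The function $\Psi$ is smooth off the hypersurfaces $X_1=0$ and $P_0=P_\pm$. The latter are uniformly regular, since $|\nabla P_0|\geq2|\nabla P_\pm|$ on them. Use stereographic charts on two complementary hemispheres. Apply Lemma~\ref{lem:carve}, with $s=1$ and $\Lambda=\mu$, on all grid cubes in $\{\vartheta>3\sigma\}$ at distance at least $\sigma$ from these hypersurfaces. We obtain a first generation of sockets. They have slopes at least $c\sigma\mu$ and fill $S^n$ up to volume $C\sigma$.

All later changes raise $\Psi$ inside these sockets. So we shall always have
$$k\log\cos\vartheta-\Psi\geq c\mu\sigma^2\ \ (\vartheta\leq\sigma/2),\qquad
k\log\cos\vartheta-\Psi\leq-c\mu\sigma^2\ \ (\vartheta\geq2\sigma).$$
Outside the pits we always take
\begin{equation}\label{eq:u0}
\Phi=\max(\Psi,k\log\cos\vartheta),\qquad u_0=\chi(\vartheta/\sigma)Y,
\end{equation}
where $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. By \eqref{eq:Y}, the hypotheses of Proposition~\ref{prop:realize} hold there.

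In that proposition we then have $u=Y$ on $\{\vartheta\leq\sigma/4\}$. Since $|\nabla Y|\geq k|Y|\tan\vartheta$, the set $\{|\nabla u|<2|u|\}$ misses $\{\vartheta=\sigma/8\}$. Hence $\phi=Y$ and $\tilde g=g_0$ near $\gamma$, and so $\tilde g\in\cG$.

\subsection{Large slopes}
Fill all sockets with plugs of type I, then fill the new sockets in the same way, and so on. Stop on reaching the sockets of generation
$$j_0=\left\lfloor\frac{\log\mu}{2a\log(1/\sigma)}\right\rfloor.$$
The whole construction will use $O(\log\mu/\log\log\mu)$ generations. Therefore all slopes are at most $\mu^{1+o(1)}$, and the steps of type I together decrease a slope by at most a factor $2$. The losses of volume, $C\sigma$ in each generation, add up to $o(\sigma\log\mu)$. So far all meshes are at least $\mu^{-1/2}$, and Lemma~\ref{lem:fill} applies.

In generation $j_0$, that lemma gives $\sum|Q|\mu/\Lambda\leq C\sigma^{-1}(1-c)^{j_0}$. Put
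$$G=\sigma^2(1-c)^{-j_0},\qquad\text{so that}\quad\log G\asymp\frac{\log\mu}{\log\log\mu}.$$
The sockets with $\Lambda<G\mu$ have total volume at most $C\sigma$. We leave them unfilled and retain the others.

\begin{proof}[Proof of Proposition~\ref{prop:main}(a)]
Fill each retained socket $Q$ with a plug of type I, and apply Proposition~\ref{prop:realize} with \eqref{eq:u0}. Let $x\in(1-3\sigma)Q$. On $B(x,\delta/2)$ the function $\Phi=\Psi$ oscillates by at least $cG\mu\delta=cG/\log\mu$. If $\phi$ had no zero in $B(x,\delta)$, the Harnack and gradient estimates together with \eqref{eq:size} would bound this oscillation by $C\log\mu$. Hence $(1-3\sigma)Q\subset T_{\mu,\delta}$.
\end{proof}

\subsection{Pits}
Let $j_1=\lceil C\log(1/\sigma)\rceil$ with $C$ large. Put $s_*=\sigma/\mu$ in case (b), and $s_*=\sigma^{-a(j_1+1)}/\mu$ in case (c). Starting from the retained sockets, go on filling with plugs of type I until the mesh first falls below $s_*$. Then fill $j_1$ successive generations with plugs of type II.

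In these steps $\Lambda\gtrapprox G\mu$ and $s\geq\mu^{-1}\exp(-C(\log\log\mu)^2)$. Hence
\begin{equation}\label{eq:deep}
\Lambda s\geq G^{1/2},
\end{equation}
and Lemma~\ref{lem:fill} applies. The pits are pairwise disjoint. The last sockets have total volume at most $C(1-c)^{j_1}\leq\sigma$. So \emph{the floors fill $S^n$ up to volume $o(\sigma\log\mu)$}.

In each pit $\Omega$, of level $b$, replace $\Psi$ by $\max(\Psi,b)$. In case (c) we shall raise $\Psi$ further, in a compact subset of $\Omega$. Write $D=\log^2\mu$ and $\Omega'=\Omega\cap\{\Psi<b+4D\}$. By \eqref{eq:deep}, $\Omega'$ is relatively compact in $\Omega$.

\begin{lemma}\label{lem:positive}
Suppose that $\Psi$ is $\mu^C$-Lipschitz. Suppose that in each pit $\Psi$ is admissible where $\Psi>b$, and that the first Dirichlet eigenvalue of $\Omega'$ is at least $2\mu^2$. Then Proposition~\ref{prop:realize} yields an eigenfunction which is positive on $\Omega\cap\{\Psi=b\}$ for every pit.
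\end{lemma}
\begin{proof}
Solve $Lv=-\mu^2$ with $v\in H^1_0(\Omega')$. The eigenvalue assumption gives $v\geq0$ and $\|v\|_{L^2}\leq C$. Thus $U=1+v\geq1$ solves $LU=0$ in $\Omega'$. Choose a moderate cutoff $\chi$ on $\Omega$, equal to $1$ where $\Psi\leq b+2D$ and to $0$ where $\Psi\geq b+3D$. By interior estimates $U$ is moderate on the support of $\chi$. In $\Omega$ put
$$\Phi=\max(\Psi,b+D),\qquad u_0=e^{b+D}\chi U.$$
Where $Lu_0\neq0$ we have $e^{b+D}\leq e^{-D}e^\Phi$, so $Lu_0$ is negligible relative to $e^\Phi$. Where $\Phi>\Psi$ we have $u_0\geq e^\Phi$. The set $\{\Psi=b\}$ lies outside $\cW$. Hence Proposition~\ref{prop:realize} applies. Where $\Psi=b$, we get $|w|\leq\mu^Ce^b<u_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}(b)]
The pits have diameter at most $\sigma/\mu$, so Lemma~\ref{lem:positive} applies. It gives $\phi>0$ on all floors.
\end{proof}

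\subsection{Trees}
In case (c) the pits are much wider than the wavelength. We raise the first eigenvalue of $\Omega'$ by removing thin tubes from it.

\begin{proof}[Proof of Proposition~\ref{prop:main}(c)]
Put $\delta=t/\mu$, and define $K$ by $K^{1-n}=C_1\omega_n(t)$, where $C_1=C_1(n)$ is large. If $t_0$ is small, then
$$8\leq K\leq t^{-2/(n-1)}\leq\frac{\log\mu}{(\log\log\mu)^6}.$$
Fix a pit $\Omega\subset B_z$. The mesh $s$ of its plug $P$ satisfies $\sigma^{-2}/\mu\leq s\leq s_*$. Use the coordinates $y$ of this plug, in which $g$ is Euclidean up to $o(1)$.

\emph{The tree.} Choose a cube of side $8^JK\delta\asymp s$ which contains $B_z$ and whose center is at distance at least $s$ from $B_z$. Then $J\to\infty$ and $J\leq C(\log\log\mu)^2$. Subdivide it repeatedly into $8^n$ equal cubes, down to side $K\delta$. Put
$$\rho_j=\frac{8^j\delta}{j+1},\qquad A_j=\exp\bigl(2\sqrt{\log\mu}+C_2KJj\bigr).$$
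By \eqref{eq:deep} and the bounds on $K$ and $J$, we have $A_J\leq G^{1/4}\leq\sigma\Lambda s/2$.

Consider a cube of side $8^jK\delta$, with $0\leq j<J$. Let $p$ be its center and $p'$ the center of its parent. Let $\alpha$ be the coordinate along the axis from $p$ to $p'$, with origin $p$, and let $\beta$ be the distance to this axis, both in units of $\rho_j$. Put $l=|p-p'|/\rho_j\leq CKJ$. On the cylinder $\{-3\leq\alpha\leq l+1,\ \beta\leq3\}$ define
$$F=A_j\bigl(e^{2\alpha+4}(\cos\beta+\tfrac12)-1\bigr).$$
For large $C_2$ we have $F<A_{j+1}$. Also $F\geq A_j$ where $\alpha\geq-1$ and $\beta\leq1$. In $\Omega$, replace $\Psi$ by the maximum of $\Psi$ and all the functions $b+F$.

\emph{Admissibility.} Suppose that $\Psi=b+F>b$ at a point of $\Omega$. Then $\alpha>-5/2$ and $\beta<2\pi/3$. We also have $\alpha<l$. Otherwise the point is within $\sqrt{10}\rho_j<\rho_{j+1}$ of $p'$. For $j<J-1$ the function of the parent cube is then larger than $F$, and for $j=J-1$ the point is outside $B_z$.

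So the point is at distance at least $\rho_j/2$ from the boundary of its cylinder. It is also at distance at least $c\sigma s$ from $\partial\Omega$, since $P\leq b+\sigma\Lambda s/2$ there. In particular $\Psi$ remains $\mu^C$-Lipschitz.

At such a point $|\nabla F|\asymp\Lambda_F:=A_je^{2\alpha}/\rho_j$, and $cA_0\mu\leq\Lambda_F\leq\mu^{3/2}$. Nearby, the $i$-th derivatives of $F$ are $O(\Lambda_F\rho_j^{1-i})$. Take $\xi$ in a plane containing the axis and the point. This plane contains the Euclidean gradient of $F$, and $\mu/\Lambda_F\to0$. Hence
$$S(F)\geq\rho_j^{-2}(F_{\alpha\alpha}+F_{\beta\beta})-o(\Lambda_F/\rho_j)\geq c\Lambda_F/\rho_j,$$
because $F_{\alpha\alpha}+F_{\beta\beta}=A_je^{2\alpha+4}(3\cos\beta+2)$ and $\cos\beta>-1/2$. Thus $b+F$ satisfies Definition~\ref{def:adm} on a ball of radius $c\sigma\rho_j$.

\emph{The eigenvalue.} Extend $f\in C_c^\infty(\Omega')$ by zero. Let $q$ be one of the cubes of side $K\delta$. Since $A_0>4D$, the function $f$ vanishes on a cylinder of radius $\delta$ and length $K\delta/4$ which starts at the center of $q$. Integrate along rays orthogonal to its axis and use the Cauchy--Schwarz inequality. On the coaxial cylinder of radius $K\delta/4$ this gives
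$$\int f^2\leq C(K\delta)^{n-1}\Bigl(\int_\delta^{K\delta}\rho^{2-n}\,d\rho\Bigr)\int|\nabla f|^2.$$
By Poincar\'e's inequality the same estimate holds on $q$. The constant in it is at most $CK^{n-1}\delta^2$ if $n\geq4$, and at most $CK^2\delta^2\log(1/t)$ if $n=3$. In both cases it is at most $C/(C_1\mu^2)$. Summing over $q$, we see that for large $C_1$ the first eigenvalue of $\Omega'$ is at least $2\mu^2$.

\emph{The volume.} Let $\phi$ be given by Lemma~\ref{lem:positive}. Suppose that $x$ lies in a floor, at distance more than $3\delta$ from all the cylinders of its pit. Since $\delta\leq\sigma^2s$, we have $\Psi=b$ on $B(x,2\delta)$. So $\phi>0$ there, and $x\notin T_{\mu,\delta}$.

Since $\rho_j\geq\delta$, the $3\delta$-neighborhoods of the cylinders of one pit have total volume at most
$$C_ns^n\sum_{j\geq0}(K(j+1))^{1-n}\leq C_ns^nK^{1-n}.$$
The floors are disjoint, and each has volume at least $c_ns^n$. Therefore
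$$\Vol(T_{\mu,\delta})\leq C_nK^{1-n}+o(\sigma\log\mu)\leq C_n\omega_n(t),$$
because $\sigma\log\mu\leq(\log\mu)^{-n}\leq t_\mu^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:fixed}

\begin{lemma}\label{lem:simple}
Let $g\in\cG$ have an eigenfunction $\phi$ which equals $Y$ near $\gamma$, with $k\geq2$. There are metrics in $\cG$, arbitrarily $C^\infty$-close to $g$, for which $\phi$ is an eigenfunction with the same eigenvalue, and this eigenvalue is simple.
\end{lemma}
\begin{proof}
Let $\psi$ lie in the same eigenspace and not be a multiple of $\phi$. Suppose that $d\phi\wedge d\psi\equiv0$. On a small open set near $\gamma$ we then have $\psi=F(Y)$, and
$$F''(Y)|\nabla Y|^2=\mu^2\bigl(YF'(Y)-F(Y)\bigr).$$
By \eqref{eq:Y}, $|\nabla Y|$ is not constant on the level sets of $Y$. So $F''=0$ and $F(Y)=cY$, which contradicts unique continuation.

Hence $d\phi\wedge d\psi\neq0$ on some ball away from $\gamma$. Since $n\geq3$, there is a field $B$ of symmetric trace-free endomorphisms, supported in this ball, with $B\nabla\phi=0$ and $\int\langle B\nabla\psi,\nabla\psi\rangle>0$. The metrics $g(e^{\tau B}\cdot,\cdot)$ have the same volume form and give the same gradient of $\phi$. So $\phi$ remains an eigenfunction with eigenvalue $\mu^2$. The first variation of the Dirichlet form is nonzero on the eigenspace, so the multiplicity drops for small $\tau\neq0$. Repeat until it equals one.
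\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The $C^\infty$ closure $\overline\cG$ is a Baire space which contains $g_0$. For each integer $i\geq100$ and each dyadic $t\leq t_0/2$, consider four requirements on a metric. Each asks for an eigenfunction with $\mu>i$ satisfying, respectively:
\begin{enumerate}
\item $\Vol(S^n\setminus T_{\mu,1/(i\mu)})<1/i$;
\item $\Vol\{\phi_\mu\leq0\}<(\log\mu)^{-i}$;
\item $\Vol(T_{\mu,t/\mu})<2C_n\omega_n(2t)$;
\item the inequality of part (ii), for some $\delta<1/(i\mu)$.
\end{enumerate}
We claim that each requirement holds on a dense open subset of $\overline\cG$.

Given $g\in\cG$, apply Proposition~\ref{prop:main} with $k$ large. Use, respectively, case (a), case (b) with $m>i+1$, case (c) with parameter $2t$, and case (c) with parameter $t_\mu$. In the last case take $\delta=t_\mu/(2\mu)$, and note that
$$\frac{\omega_n(t_\mu)}{t_\mu}\leq\frac{C(\log\log\mu)^{3n-2}}{(\log\mu)^{(n-1)/2}}.$$
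By Lemma~\ref{lem:simple} we may assume that the eigenvalue is simple. Then the eigenvalue and the suitably normalized eigenfunction depend continuously on the metric. Since $\phi$ changes sign near each of its zeros, the nodal set varies continuously in the Hausdorff distance. Also, $\Vol\{\phi\leq0\}$ is upper semicontinuous. We have left room in the radii and in the constants, so each requirement persists under small perturbations. This proves the claim.

By Baire's theorem, a dense subset of $\overline\cG$ satisfies all the requirements at once. These metrics have properties (i)--(iii). Indeed, general $t$ in (i) follows from dyadic $t$ by monotonicity, after increasing $C_n$.
\end{proof}

\section{Discussion}\label{sec:discussion}

On smooth surfaces, Jakobson and Mangoubi \cite{JM} proved the linear lower bound, and the upper bound $C\delta\operatorname{length}(\cN_\mu)$. Together with the estimate $\operatorname{length}(\cN_\mu)\leq C\mu$ of \cite{O1}, this gives Theorem~\ref{thm:JM} for every smooth surface. By Theorem~\ref{thm:sharp}, both halves of Theorem~\ref{thm:JM} fail for smooth metrics in every higher dimension.

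One quantitative question is not settled here. Let $\kappa_n$ be the infimum of the exponents $\kappa$ for which the bound $\Vol(T_{\mu,\delta})\geq c\mu\delta/\log^\kappa(2+\mu)$, $\mu\delta\leq1/2$, holds on every smooth closed $n$-manifold. We have proved that
$$\frac{n-1}2\leq\kappa_n\leq n-2.$$
Thus $\kappa_3=1$, although our two bounds in dimension three still differ by a power of $\log\log\mu$. We do not know the value of $\kappa_n$ for $n\geq4$.

\begin{thebibliography}{NPS}

\bibitem[Bru]{Bru} J. Br\"uning, \emph{\"Uber Knoten von Eigenfunktionen des Laplace--Beltrami-Operators}, Math. Z. \textbf{158} (1978), 15--21.

\bibitem[DSZ]{DSZ} N. Dencker, J. Sj\"ostrand and M. Zworski, \emph{Pseudospectra of semiclassical (pseudo-) differential operators}, Comm. Pure Appl. Math. \textbf{57} (2004), 384--415.

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93} (1988), 161--183.

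\bibitem[FS]{FS} K. Funano and Y. Sakurai, \emph{Concentration of eigenfunctions of the Laplacian on a closed Riemannian manifold}, arXiv:1712.09084.

\bibitem[GM]{GM} B. Georgiev and M. Mukherjee, \emph{Some remarks on nodal geometry in the smooth setting}, arXiv:1608.05344.

\bibitem[Gl]{Gl} A. Gl\"ucksam, \emph{Optimal growth of frequently oscillating subharmonic functions}, arXiv preprint.

\bibitem[JM]{JM} D. Jakobson and D. Mangoubi, \emph{Tubular neighborhoods of nodal sets and Diophantine approximation}, arXiv:0707.4045.

\bibitem[L1]{L1} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. \textbf{187} (2018), 221--239.

\bibitem[L2]{L2} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. \textbf{187} (2018), 241--262.

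\bibitem[LM]{LM} A. Logunov and E. Malinnikova, \emph{Quantitative propagation of smallness for solutions of elliptic equations}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[MW]{MW} S. Muirhead and I. Wigman, \emph{Sign-balance of random Laplace eigenfunctions}, arXiv:2604.22567.

\bibitem[NPS]{NPS} F. Nazarov, L. Polterovich and M. Sodin, \emph{Sign and area in nodal geometry of Laplace eigenfunctions}, Amer. J. Math. \textbf{127} (2005), 879--910.

\bibitem[O1]{O1} OpenAI, \emph{Sharp nodal length on smooth surfaces}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, September 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, September 2026, github.com/openai/math.

\bibitem[W]{W} Z. Wang, \emph{Sharp lower bounds for the volumes of nodal and positivity sets of harmonic functions}, arXiv:2609.11444.

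\end{thebibliography}

\end{document}
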